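\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\const}{\mathrm{const}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Bulk universality for continuous potentials]{Bulk universality for orthogonal, symplectic and general $\beta$ ensembles with continuous potentials}
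\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove bulk universality at fixed energy for every $\beta>0$ and every continuous confining potential. The local statistics converge to those of the $\Sine$ process at almost every point where the equilibrium measure has positive density. Nothing is assumed about the smoothness of the potential or the shape of the support. Near a point where the density is bounded above and below, universality holds if and only if the equilibrium measure is differentiable at that point. For $\beta=1$ and $4$ we also obtain the convergence of the matrix kernels, which Deift and Gioev proved for polynomial potentials.

The proof rests on two deterministic estimates for weighted polynomials in $L^\beta$. Lagrange interpolation at the random points converts them into two-sided bounds for the characteristic polynomial on the microscopic scale. Neither asymptotics of orthogonal polynomials nor loop equations are used.
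\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Fix $\beta>0$. We study $N$ random points in a set $\Sigma\subset\R$ with joint density
\begin{equation}\label{ens}
\frac1{Z}\,|\Delta(x)|^\beta\prod_{j=1}^N h(x_j)e^{-\beta NV(x_j)},\qquad \Delta(x)=\prod_{j<k}(x_k-x_j).
\end{equation}
For $\beta=1,2,4$ they are the eigenvalues of an orthogonal, unitary or symplectic invariant ensemble. Our standing assumptions are as follows. The set $\Sigma$ is a finite union of nondegenerate closed intervals, possibly unbounded. The Borel function $h\ge0$ is bounded, and positive almost everywhere on $\Sigma$. The potential $V:\Sigma\to\R$ is continuous, and for some $c>0$
\begin{equation}\label{growth}
V(x)\ge(1+c)\log\jb x-C,\qquad \jb z=(1+|z|^2)^{1/2}.
\end{equation}
The main case is $\Sigma=\R$, $h=1$.

For a measure $\alpha$ write $L_\alpha(z)=\int\log|z-t|\,d\alpha(t)$. The equilibrium measure $\mu$ minimizes $\int(2V-L_\mu)\,d\mu$ among probability measures on $\Sigma$. It has compact support and finite logarithmic energy. With a suitable constant, the function $U=L_\mu+\const$ is continuous on $\C$ and satisfies
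\begin{equation}\label{EL}
U\le V\ \text{ on }\Sigma,\qquad U=V\ \text{ on }\supp\mu
\end{equation}
(see \cite[Chapter I]{ST}). We denote by $\mu'$ the density of the absolutely continuous part of $\mu$. In this generality $\mu$ may have a singular part, and its support may be a Cantor set.

Given $E\in\R$ and $\rho>0$, set
\[
\xi_j=N\rho\,(x_j-E),\qquad X_N=\sum_{j=1}^N\delta_{\xi_j},
\]
and let $R_{N,l}$ be the $l$-point correlation function of $X_N$. In the Gaussian case $V=x^2/4$, with $|E|<2$ and $\rho=\mu'(E)$, Valk\'o and Vir\'ag \cite{VV} proved that $X_N$ converges in law for the vague topology. The limit is the $\Sine$ process, normalized here to have density one. We write $R_l^{(\beta)}$ for its correlation functions. The bulk Universality Conjecture predicts the same limit for general $V$, at points where the equilibrium density is positive.

For $\beta=2$ the first general results were those of \cite{PS} and \cite{DKMVZ}. Levin and Lubinsky \cite{LL1} reduced the hypotheses to local ones: near $E$, the measure $\mu$ has a positive continuous density and $V'$ is continuous. They also obtained results on convergence in measure \cite{LL2}. For a fixed orthogonality measure, necessary and sufficient conditions are given in \cite{ELW}. All of these works use the Christoffel--Darboux kernel.

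For $\beta=1$ and $4$, Deift and Gioev \cite{DG} proved universality of the matrix kernels for weights $e^{-V}$ with $V$ a polynomial. Shcherbina \cite{Sh1,Sh2} treated real analytic potentials with generic behavior, with one or several intervals of support. For general $\beta$, universality in various senses was proved for smooth one-cut regular potentials in \cite{BEY1,BEY2,BFG,LSY}, and for generic analytic multi-cut potentials in \cite{Sh3,Be}. Two new approaches have appeared recently. Bourgade and Huang \cite{BH} characterize the limit by loop equations and apply this to one-cut regular potentials. Chabredier and Lebl\'e \cite{CL} characterize it by Dobrushin--Lanford--Ruelle (DLR) equations. They point out that this gives universality whenever the local laws of Peilen \cite{Pe} apply, that is, for sufficiently smooth potentials in the multi-cut noncritical regime. To our knowledge, every fixed energy result for $\beta\ne2$ requires both smoothness of $V$ and global assumptions on $\mu$.

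Our first theorem needs neither.

\begin{theorem}\label{Tae}
Let $\beta>0$. The following holds for Lebesgue almost every $E$ with $\mu'(E)>0$. If $\rho=\mu'(E)$, then $X_N$ converges in law to $\Sine$, and for all $l\ge1$ and $p<\infty$
\[
R_{N,l}\to R_l^{(\beta)}\qquad\text{in }L^p_\loc(\R^l).
\]
If in addition $V$ is differentiable at $E$ and $h$ is continuous at $E$, the convergence is locally uniform.
\end{theorem}

Where the density is bounded above and below, we can say exactly which points are exceptional.

\begin{theorem}\label{Tpt}
Let $\beta>0$ and $\rho>0$. Suppose that in a neighborhood of $E$ the measure $\mu$ is absolutely continuous, with density bounded away from $0$ and $\infty$. Suppose also that $h$ is continuous and positive at $E$. Then the following are equivalent:
\begin{itemize}
\item[(a)] $\mu([E,E+t])/t\to\rho$ and $\mu([E-t,E])/t\to\rho$ as $t\downarrow0$;
\item[(b)] $X_N$ converges in law to $\Sine$.
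\end{itemize}
When they hold, $R_{N,l}\to R_l^{(\beta)}$ locally uniformly for every $l\ge1$.
\end{theorem}

In particular, for $h=1$, universality holds at every point near which $\mu$ has a positive continuous density. If $V$ is real analytic on $\R$, this covers all but finitely many points of $\supp\mu$ \cite{DKM}, whether or not $V$ is critical. On the other hand, any probability measure $\mu$ with bounded density on $\Sigma=[-1,1]$ is the equilibrium measure of $V=L_\mu$. Hence Theorem \ref{Tpt} shows that the exceptional set in Theorem \ref{Tae} cannot be removed.

We now turn to the matrix kernels of \cite{TW,DG}, which we write directly in the rescaled variable. Let $v(\xi)$ be the weight $he^{-\beta NV}$ evaluated at $E+\xi/(N\rho)$, and zero if that point is not in $\Sigma$. For $\beta=1$, $N$ even and $0\le j,k<N$, put
\begin{gather*}
\psi_j=\xi^jv,\qquad \Psi_j(\xi)=\frac12\int\sgn(\xi-t)\psi_j(t)\,dt,\qquad (M_N)_{jk}=\int\psi_j\Psi_k,\\
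S_{N,1}(\xi,\eta)=-\sum_{j,k}\psi_j(\xi)(M_N^{-1})_{jk}\Psi_k(\eta).
\end{gather*}
For $\beta=4$ and $0\le j,k<2N$, put
\begin{gather*}
\psi_j=\xi^jv^{1/2},\qquad (M_N)_{jk}=\frac12\int\big(\xi^j(\xi^k)'-(\xi^j)'\xi^k\big)v\,d\xi,\\
S_{N,4}(\xi,\eta)=\sum_{j,k}\psi_j'(\xi)(M_N^{-1})_{jk}\psi_k(\eta).
\end{gather*}
With the convention $\Psi_k'=\psi_k$, the matrix kernels are
\begin{equation}\label{K}
\begin{aligned}
K_{N,1}&=\begin{pmatrix}S_{N,1}(\xi,\eta)&-\partial_\eta S_{N,1}(\xi,\eta)\\[2pt] \int_\eta^\xi S_{N,1}(t,\eta)\,dt-\frac12\sgn(\xi-\eta)&S_{N,1}(\eta,\xi)\end{pmatrix},\\
K_{N,4}&=\frac12\begin{pmatrix}S_{N,4}(\xi,\eta)&-\partial_\eta S_{N,4}(\xi,\eta)\\[2pt] \int_\eta^\xi S_{N,4}(t,\eta)\,dt&S_{N,4}(\eta,\xi)\end{pmatrix}.
\end{aligned}
\end{equation}
Let $K^{(1)}$ and $K^{(4)}$ be the same matrices with $S_{N,1}$ replaced by $\frac{\sin\pi(\xi-\eta)}{\pi(\xi-\eta)}$ and $S_{N,4}$ by $\frac{\sin2\pi(\xi-\eta)}{\pi(\xi-\eta)}$. They are the limits of $K_{N,1}$ and $K_{N,4}$ in the Gaussian case at $E=0$ (see for instance \cite[Theorem 1.1]{DG}).

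\begin{theorem}\label{Tker}
Assume the hypotheses of Theorem \ref{Tpt} and condition {\rm(a)}. Suppose either that $\beta=1$ and $N$ is even, or that $\beta=4$ and $V,h$ are $C^1$ near $E$. Then $K_{N,\beta}\to K^{(\beta)}$ locally uniformly in $\R^2$.

For $\beta=1$ and $N$ even, under the standing assumptions alone, $K_{N,1}\to K^{(1)}$ in $L^p_\loc(\R^2)$ for all $p<\infty$, at almost every $E$ with $\rho=\mu'(E)>0$.
\end{theorem}

The $C^1$ condition for $\beta=4$ is there because $K_{N,4}$ contains the derivative of the weight.

\begin{remark}\label{Rvary}
The potential and the energy may depend on $N$. Let $\Sigma=\R$ and $h=1$. Suppose that $V_N\to V$ locally uniformly, that \eqref{growth} holds uniformly in $N$, and that near $E$ the equilibrium measures have densities converging uniformly to a positive continuous function. Then the convergence statements of Theorems \ref{Tpt} and \ref{Tker} hold along any $E_N\to E$, with $\rho=\mu'(E)$. For the kernel $K_{N,4}$ we also require $V_N\to V$ in $C^1$ near $E$. See Subsection \ref{ssvary}. After the Mhaskar--Rakhmanov--Saff rescaling the ensembles of \cite{DG} are of this type, so the limits in \cite[Theorem 1.1]{DG} are a special case. Unlike \cite{DG}, we give no rate of convergence.
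\end{remark}

\begin{remark}
Theorems \ref{Tae} and \ref{Tpt} include $\beta=1$ with $N$ odd. They also give universality of the gap probabilities, since $\Sine$ almost surely has no point at a prescribed location.
\end{remark}

We now describe the method and its sources. The main task is to control the microscopic scale when nothing is known about $\mu$. We do this with two estimates for weighted polynomials. The first limits the size near $E$ of a polynomial with given $L^\beta$ norm. The second produces a polynomial that nearly attains this size. Both come from one perturbation of $U$, which sweeps the irregular part of $\mu$ onto a set where $\mu$ is well behaved. The sweeping is a constrained equilibrium problem of the kind introduced by Rakhmanov \cite{Ra}.

We then interpolate the nearly extremal polynomial at the random points. An exact identity for Lagrange polynomials shows that the characteristic polynomial is itself nearly extremal. Identities of this type were used by Ameur \cite{Am}, and on the line by Ameur, Marceca and Romero \cite{AMR}, to study separation at low temperature. Passing to a limiting entire function, as Lubinsky \cite{Lu} does for $\beta=2$, we find that every limit point of $X_N$ solves the DLR equations of \cite{DHLM} and has small discrepancy.

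The last step is the uniqueness of such solutions. Uniqueness theorems were proved by Assiotis \cite{As} for stationary solutions of finite energy, and in \cite{CL} under a bound on the number variance. We need a variant with an almost sure hypothesis, and we include a proof. Its ideas come from those papers and from \cite{FP,EHL}.

Section \ref{s2} states three auxiliary theorems, and Section \ref{s3} deduces the main results from them. The auxiliary theorems are proved in Sections \ref{s4}, \ref{s5} and \ref{s6}.

\medskip
\noindent\textbf{Notational remark:} Constants $c,C>0$ do not depend on $N$ and may vary from line to line, and $N$ is always large. We write $\|\alpha\|$ for the mass of a positive measure, $|B|$ for Lebesgue measure, and $kJ$ for the interval concentric with $J$ and $k$ times as long. We put $\HH=\{z:\im z\ge1\}$. A point configuration is identified with its counting measure.

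\section{Auxiliary results}\label{s2}

For a function $f$, a set $B$ and a measure $\alpha$ define
\[
f^{(N)}(z)=Nf\Big(E+\frac z{N\rho}\Big),\qquad B^{(N)}=N\rho\,(B-E),\qquad \alpha^{(N)}(B^{(N)})=N\alpha(B).
\]
Then $(L_\alpha)^{(N)}=L_{\alpha^{(N)}}+\const$. Let $\nu_N=\mu^{(N)}$ and
\begin{equation}\label{uN}
u_N(z)=\pi+\int\Big(\log\Big|\frac{z-t}{i-t}\Big|+\frac{t\re z}{1+t^2}\Big)\,d\nu_N(t).
\end{equation}
Thus $u_N=U^{(N)}-a_N\re z-b_N$ with real constants $a_N,b_N$. If $\nu_N$ is replaced by Lebesgue measure, the right side of \eqref{uN} becomes $\pi|\im z|$. Set
\begin{equation}\label{wN}
w_N(\xi)=\frac{h(E+\xi/(N\rho))}{h(E)}\exp\Big(-\beta u_N(\xi)-\beta(V-U)^{(N)}(\xi)\Big)
\end{equation}
on $\Sigma^{(N)}$, and $w_N=0$ elsewhere. The rescaled weight $v$ is a constant multiple of $e^{-\beta a_N\xi}w_N(\xi)$. The constant affects neither $X_N$ nor the kernels, and we take it to be one. For a complex polynomial $p$ and $m\in\R$ write
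\[
\hat p(z)=e^{-a_Nz}p(z),\qquad [p]_m=\int|\hat p(\xi)|^\beta w_N(\xi)\jb\xi^{-m}\,d\xi .
\]

Let $u$ be continuous for $\im z\ge0$, harmonic for $\im z>0$, and $O(\jb z^{3/2})$. We consider the following conditions along a sequence of integers $N\to\infty$.

\begin{itemize}
\item[(A)] $u_N\to u$ locally uniformly in $\{\im z>0\}$, and $w_N\to e^{-\beta u}$ in $L^p_\loc(\R)$ for every $p<\infty$.
\item[(B)] For all $\eps>0$ and $m\ge0$ there is a $C$ with this property. For each $R$, all $N\ge N_0(\eps,m,R)$ and all $p$ of degree at most $N$,
\[
|\hat p(z)|\le C\jb z^Ce^{u(z)+\eps\im z}\,[p]_m^{1/\beta},\qquad z\in\HH,\ |z|\le R.
\]
\item[(C)] For every $\eps>0$ there are a $C$ and polynomials $q_N$ of degree less than $N$ such that $[q_N]_{-2\beta}\le C$ and
\[
\liminf_{N\to\infty}|\hat q_N(z)|\ge C^{-1}\jb z^{-C}e^{u(z)-\eps\im z},\qquad z\in\HH .
\]
\end{itemize}

\begin{theorem}\label{Tpoly}
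{\rm(i)} For almost every $E$ with $\rho=\mu'(E)>0$, conditions {\rm(A)--(C)} hold along the full sequence with $u=\pi\im z$.

{\rm(ii)} Assume the hypotheses of Theorem \ref{Tpt}, and let $\nu_N\to\nu$ vaguely along a subsequence. Then {\rm(A)--(C)} hold along it, with $u$ given by \eqref{uN} for the measure $\nu$. Moreover $w_N\to e^{-\beta u}$ locally uniformly.
\end{theorem}

We record a consequence of (B). Reflect the zeros of $p$ that lie in the upper half-plane, and call the result $p^*$. Then $|p^*|=|p|$ on $\R$ and $|p(x+iy)|\le|p^*(x+i(|y|+1))|$. So (B) bounds $\hat p$ on every disk. Now let $p(z_1,\dots,z_l)$ have degree at most $N$ in each variable, and put $\hat p=e^{-a_N\sum z_k}p$. Treating one variable at a time, we get for large $N$
\begin{equation}\label{multi}
\sup_{|z_1|,\dots,|z_l|\le R}|\hat p(z)|^\beta\le C_{R,l,m}\int_{\R^l}|\hat p(\xi)|^\beta\prod_{k=1}^lw_N(\xi_k)\jb{\xi_k}^{-m}\,d\xi .
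\end{equation}

Next we describe the limit objects. Suppose that a configuration $X$ satisfies
\begin{equation}\label{disc}
X([0,x])=x+O(\log^2x),\qquad X([-x,0])=x+O(\log^2x),\qquad x\to\infty .
\end{equation}
Summation by parts shows that
\[
H_X(z)=\lim_{R\to\infty}\sum_{t\in X,\ |t|<R}\log\Big|\frac{z-t}{i-t}\Big|
\]
exists, and that $\nabla H_X(iy)\to(0,\pi)$ as $y\to\infty$. We call a simple point process $X$ a \emph{Gibbs state} if it has two properties. First, \eqref{disc} holds almost surely, with a random implied constant. Second, for each bounded interval $I$, conditionally on $X\setminus I$ and on $n=X(I)$, the points in $I$ have density on $I^n$ proportional to
\begin{equation}\label{DLR}
|\Delta(\xi)|^\beta\prod_{j=1}^ne^{\beta H_{X\setminus I}(\xi_j)}.
\end{equation}

Define the random objects
\[
P_N(z)=\prod_{j=1}^N(z-\xi_j),\qquad F_N=\frac{\hat P_N}{[P_N]_{\beta+2}^{1/\beta}},\qquad \Lambda_N=\sum_{j=1}^N\jb{\xi_j}^{-2}.
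\]
The denominator is finite for large $N$ by \eqref{growth}.

\begin{theorem}\label{Tlim}
Assume {\rm(A)--(C)}. Then $\E e^{\beta\Lambda_N/2}\le C$. Every subsequence has a further subsequence along which $(F_N,X_N)$ converges in law, for the locally uniform and vague topologies, to a pair $(F,X)$ with the following properties.
\begin{itemize}
\item[(i)] $F$ is a real entire function with only real zeros, and $X$ is its zero set. Almost surely $\log|F|=u+O(\log\jb z)$ on $\HH$.
\item[(ii)] For a bounded interval $I$ let $F_I=F/\prod_{t\in X\cap I}(z-t)$. Given $X\setminus I$ and $X(I)$, the points in $I$ have density proportional to $|\Delta(\xi)|^\beta\prod_j|F_I(\xi_j)|^\beta e^{-\beta u(\xi_j)}$.
\item[(iii)] If \eqref{disc} holds almost surely, then $\nabla u(iy)$ has a limit $(\alpha,\pi)$ as $y\to\infty$, and $\log|F|=H_X+\alpha\re z+\const$.
\item[(iv)] If $u=\pi\im z$, then $X$ is a Gibbs state and $\log|F|=H_X+\const$.
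\end{itemize}
\end{theorem}

\begin{theorem}\label{Tuniq}
For each $\beta>0$, all Gibbs states have the same law.
\end{theorem}

\section{Proofs of Theorems \ref{Tae}, \ref{Tpt} and \ref{Tker}}\label{s3}

\subsection{Proof of Theorem \ref{Tae} and of sufficiency in Theorem \ref{Tpt}}
Condition (a) is equivalent to the vague convergence of $\nu_N$ to Lebesgue measure. So in both theorems, Theorem \ref{Tpoly} gives (A)--(C) with $u=\pi\im z$. By Theorems \ref{Tlim} and \ref{Tuniq}, $X_N$ converges to the unique Gibbs state. This applies in particular to the Gaussian ensemble, so the Gibbs state is $\Sine$.

Fix $l$. For $z\in\C^l$ and $t\in\R^{N-l}$ let $p_t(z)=\Delta(z)\prod_{k,j}(z_k-t_j)$. By the definition of the correlation functions, there is a positive measure $m_N$ such that
\[
R_{N,l}(\xi)=G_N(\xi)\prod_{k=1}^lw_N(\xi_k),\qquad G_N(z)=\int|\hat p_t(z)|^\beta\,dm_N(t).
\]
Apply \eqref{multi} with $m=2$ and integrate in $t$. This gives
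\[
\int\sup_{|z_k|\le R}|\hat p_t(z)|^\beta\,dm_N(t)\le C\int R_{N,l}(\xi)\prod_k\jb{\xi_k}^{-2}\,d\xi\le C\,\E\Lambda_N^l\le C .
\]
By Cauchy's estimates for $\hat p_t$, the functions $G_N$ are locally bounded and locally H\"older of exponent $\min(1,\beta)$, uniformly in $N$.

Since $X_N([-R,R])\le\jb R^2\Lambda_N$, all moments of the local counts are bounded. Hence the factorial moment measures of $X_N$ converge vaguely to those of $\Sine$. As $w_N\to1$ in $L^1_\loc$, this identifies every locally uniform limit point of $G_N$. Therefore
\begin{equation}\label{GN}
G_N\to R_l^{(\beta)}\qquad\text{locally uniformly in }\R^l .
\end{equation}
Convergence of $R_{N,l}$ in $L^p_\loc$ now follows from (A). It is locally uniform whenever $w_N\to1$ locally uniformly, as is the case in Theorem \ref{Tpt}. Finally, suppose that $V$ is differentiable and $h$ is continuous at $E$. Then $\log w_N$ is an affine function plus a locally uniform $o(1)$. By (A) the affine function tends to zero, so again $w_N\to1$ locally uniformly. \qed

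\begin{remark}
Take $\beta=2$, $\Sigma=[-1,1]$ and $V=0$, and let $p_j$ be the orthonormal polynomials for $h\,dx$. Here $\mu$ is the arcsine law and $w_N(0)\to1$. So \eqref{GN} with $l=1$ gives
\[
\frac1N\sum_{j<N}p_j(E)^2\to\frac1{\pi h(E)\sqrt{1-E^2}}\qquad\text{for almost every }E
\]
whenever $h$ is bounded and positive almost everywhere. M\'at\'e, Nevai and Totik \cite{MNT} proved this limit under Szeg\H{o}'s condition, which is not needed here.
\end{remark}

\subsection{Proof of necessity in Theorem \ref{Tpt}}
Assume (b). Every subsequence of $\nu_N$ has a vague limit point $\nu$, and $\nu$ has bounded density. We must show that $\nu$ is Lebesgue measure.

Apply Theorems \ref{Tpoly}(ii) and \ref{Tlim}. The limit $X$ is $\Sine$, which is a Gibbs state. So part (iii) of Theorem \ref{Tlim} applies, and the conditional density in part (ii) equals \eqref{DLR} multiplied by $\prod_je^{\beta(\alpha\xi_j-u(\xi_j))}$. It must also be proportional to \eqref{DLR}. Hence $u(\xi)-\alpha\xi$ is constant on $\R$.

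By Schwarz reflection, $\partial_yu$ extends to a harmonic function on $\C$ that is even in $y$. It is bounded, because for $y>0$ it is $\pi$ times the Poisson integral of $\nu$. So it is constant, and the constant is $\pi$ by part (iii). Thus $\nu$ is Lebesgue measure. \qed

\subsection{Proof of Theorem \ref{Tker}}
It is enough to show that $K_{N,\beta}$ has a limit depending only on $\beta$, since the Gaussian case then identifies it. Let $s=2$ if $\beta=1$, and $s=1$ if $\beta=4$. Write $Z_n$, $\E_n$ and $P$ for the partition function, expectation and characteristic polynomial of $n$ points with weight $v$. We use the identity
\begin{equation}\label{BS}
\sum_{j,k}z_1^j(M_N^{-1})_{jk}z_2^k=c_\beta\frac{N!\,Z_{N-s}}{(N-s)!\,Z_N}\,(z_1-z_2)\,\E_{N-s}\big[(P(z_1)P(z_2))^{2/s}\big],
\end{equation}
where $c_1=-2$ and $c_4=2$ (compare \cite{BS}).

To check it, let $\mathfrak m$ be an antisymmetric bilinear form on polynomials. De Bruijn's formula reads
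\[
\Pf\big(\mathfrak m(\xi^j,\xi^k)\big)_{j,k<2n}=\frac1{2^nn!}\,\mathfrak m^{\otimes n}(\Delta).
\]
It gives $\Pf M_N=(-2)^{-N/2}Z_N/N!$ for $\beta=1$, and $\Pf M_N=2^{-N}Z_N/N!$ for $\beta=4$. Now add $t(\delta_{z_1}\otimes\delta_{z_2}-\delta_{z_2}\otimes\delta_{z_1})$ to $\mathfrak m$. The logarithmic derivative of de Bruijn's formula at $t=0$ is \eqref{BS}, with both sides negated.

Let $D_N(z_1,z_2)$ be the left side of \eqref{BS} multiplied by $e^{-2a_N(z_1+z_2)/s}$. Put $m=2\beta+3$ and
\[
\Theta_N(f)=\int_{\R^s}|\Delta(y)|^\beta\prod_{k=1}^s|f(y_k)|^\beta w_N(y_k)\jb{y_k}^{-m}\,dy .
\]
For an ordered $s$-tuple $\mathbf t$ of distinct points of $X_N$, let $F_{N,\mathbf t}=F_N/\prod_k(z-t_k)$. We claim that
\begin{equation}\label{DN}
D_N(z_1,z_2)=c_\beta\,\E\sum_{\mathbf t}\ \prod_{k=1}^s\jb{t_k}^{-m}\cdot\frac{(z_1-z_2)\big(F_{N,\mathbf t}(z_1)F_{N,\mathbf t}(z_2)\big)^{2/s}}{\Theta_N(F_{N,\mathbf t})}.
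\end{equation}
Indeed, $4/s=\beta s$, so the fraction does not change when $F_N$ is multiplied by a real constant. It therefore depends only on the other $N-s$ points. Integrating over $\mathbf t$ cancels $\Theta_N$ and leaves \eqref{BS}.

By \eqref{multi}, the fraction is bounded by a deterministic constant for $z_1,z_2$ in a compact set. Take a subsequence as in Theorem \ref{Tlim}, and use Skorokhod's theorem to make the convergence almost sure. By the normalization of $F_N$,
\[
\int_{|y|>R}|F_N|^\beta w_N\jb y^{\beta-m}\,dy\le R^{-1}.
\]
Together with (A) and $|\Delta(y)|\le\prod_k\jb{y_k}$, this shows that for each convergent tuple, $\Theta_N(F_{N,\mathbf t})$ tends to the same integral formed with $F$ and weight one. The tuples with a point outside $[-R,R]$ contribute at most $CR^{-1}\E\Lambda_N^s$ to \eqref{DN}. The sum over the other tuples is uniformly integrable. So we may pass to the limit in \eqref{DN}. By Theorem \ref{Tlim}(iv), $X$ determines $F$ up to a real factor, and the limit depends only on $\beta$. By Vitali's theorem, $D_N$ converges locally uniformly in $\C^2$, with all its derivatives.

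For $\beta=1$ we have
\[
-\partial_\eta S_{N,1}(\xi,\eta)=w_N(\xi)w_N(\eta)D_N(\xi,\eta),\qquad S_{N,1}(\xi,\xi)=R_{N,1}(\xi),
\]
the second identity being standard \cite{TW}. The other entries of \eqref{K} are obtained by integrating over bounded intervals. This proves both statements for $\beta=1$.

For $\beta=4$ we have $S_{N,4}=\partial_\xi\big[(w_N(\xi)w_N(\eta))^{1/2}D_N(\xi,\eta)\big]$. By the $C^1$ hypothesis, $(\log w_N)'$ is a constant plus a locally uniform $o(1)$. The constant tends to zero because $w_N\to1$. Thus $w_N\to1$ in $C^1_\loc$, and all the entries converge. \qed

\section{Estimates for weighted polynomials and proof of Theorem \ref{Tpoly}}\label{s4}

We use the \emph{principle of domination} \cite[Theorem II.3.2]{ST}. Let $\alpha\ne0$ and $\alpha'$ be compactly supported positive measures in $\C$, where $\alpha$ has finite energy and $\|\alpha'\|\le\|\alpha\|$. If $L_{\alpha'}\le L_\alpha+c$ holds $\alpha$-almost everywhere, then it holds on $\C$. When $\|\alpha'\|<\|\alpha\|$, compact support of $\alpha'$ can be replaced by $\int\log\jb t\,d\alpha'<\infty$. To see this, apply the principle to the subharmonic function $\max(L_{\alpha'},L_\alpha+c-1)$, which equals $L_\alpha+c-1$ near infinity.

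Let $\theta(t)=\frac12\log(1+t^{-2})$. For a measure $\alpha$ on $\R$,
\begin{equation}\label{theta}
L_\alpha(\xi+i)-L_\alpha(\xi)=\theta*\alpha(\xi),\qquad\xi\in\R .
\end{equation}
Since $e^{\theta/2}$ is locally integrable, Jensen's inequality gives, for positive $\alpha$ and intervals $I$,
\begin{equation}\label{jensen}
\int_Ie^{\theta*\alpha}\,d\xi\le C\qquad\text{if }\|\alpha\|\le\tfrac12\text{ and }|I|\le1 .
\end{equation}

Let $\mathcal B$ be the set of interior points $E$ of $\Sigma$ such that $\mu'(E)>0$, $h(E)>0$, $E$ is a Lebesgue point of $h$, and
\[
|\mu-\mu'(E)\,dx|\,([E-r,E+r])=o(r),\qquad r\to0 .
\]
It contains almost every point where $\mu'>0$. In case (i) of Theorem \ref{Tpoly} we take $E\in\mathcal B$, and then $\nu_N$ tends vaguely to $\nu=d\xi$.

\subsection{Proof of (A)}
In both cases $\nu_N([-r,r])\le Cr$ for all $r>0$, and $\nu$ has bounded density. So $u$ is continuous and $O(\jb z^{3/2})$. The integrand in \eqref{uN} is $O(t^{-2})$, hence $u_N\to u$ locally uniformly in $\{\im z>0\}$.

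On the real line $u_N(\xi)=u_N(\xi+i)-\theta*\nu_N(\xi)$. Truncating the integrable singularity of $\theta$, we see that $\theta*\nu_N\to\theta*\nu$ in $L^1_\loc$. In case (ii) the densities of $\nu_N$ are bounded on compact sets, uniformly for large $N$, so this convergence is locally uniform. Also $V=U$ near $E$, and the claim follows.

In case (i), $E$ is a density point of $\supp\mu$, on which $V=U$. Hence $w_N\to1$ locally in measure. Moreover $w_N\le Ce^{\beta\theta*\nu_N}$ on compact sets. Given $p$, a short enough interval $I$ has $p\beta\nu_N(3I)\le\frac12$ for large $N$. The mass outside $3I$ makes a bounded contribution to $\theta*\nu_N$ on $I$. So $w_N$ is bounded in $L^p(I)$ by \eqref{jensen}. As $p$ is arbitrary, (A) follows.

\subsection{Construction of barriers}
Put $\gamma=2+2\beta$ and let $0<\eps<1$. An \emph{$\eps$-barrier at $E$} is a continuous function $W=L_\omega+\const$ with the properties listed below. Here $\omega$ is a nonatomic signed measure on $\R$ of total mass zero, with $\int\log\jb t\,d|\omega|<\infty$. There must exist constants $M,\delta>0$, a compact interval $J\ni E$, and a Borel set $S\subset3J\cap\supp\mu$ with $\inf_Sh>0$ and with $E$ as a density point, such that:
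\begin{itemize}
\item[(W1)] $W\ge0$ on $\C$, and $W(x+iy)\ge\delta$ when $x\notin2J$ and $0\le y\le\delta$;
\item[(W2)] $\mu+\omega\le M1_S\,dx+\mu|_{\R\setminus3J}$;
\item[(W3)] $\mu-\omega\ge M^{-1}1_{3J}\,dx$ on $\R$, and $\mu\le M\,dx+\gamma^{-1}(\mu-\omega)$ on $3J$;
\item[(W4)] $W^{(N)}(z)\le\eps\im z+o(1)$ locally uniformly in $\HH$.
\end{itemize}
We will prove (B) by comparison with $U+W$, and (C) by discretizing $U-W$. By (W2) the first has no irregular positive mass near $E$. By (W3) the second has that mass $\gamma$ times over. By (W4) both are close to $U$ on the microscopic scale.

\begin{lemma}\label{sweep}
Let $S\subset\R$ be a bounded Borel set and $\lambda>0$. Let $b$ be a compactly supported positive measure with $\|b\|<\lambda|S|$. Then there is a function $\tau$ with $0\le\tau\le\lambda1_S$ and $\int\tau=\|b\|$, and a real constant $c$, such that
\[
W_0=L_{\tau\,dx}-L_b+c
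\]
is nonnegative on $\C$ and vanishes almost everywhere on $S\cap\{\tau<\lambda\}$.
\end{lemma}

\begin{proof}
We may assume $b\neq0$. Minimize $\int(2L_b-L_{\tau\,dx})\tau\,dx$ over the admissible $\tau$. They form a weakly compact convex subset of $L^2(S)$. The functional is weakly continuous there, since $L_b\in L^2(S)$ and the logarithmic kernel is Hilbert--Schmidt on $S$.

A minimizer $\tau$ also minimizes the linear functional $\tau_1\mapsto\int(L_b-L_{\tau\,dx})\tau_1\,dx$. So for some $c$, the function $L_b-L_{\tau\,dx}$ is at most $c$ almost everywhere on $\{\tau>0\}$, and at least $c$ almost everywhere on $S\cap\{\tau<\lambda\}$. The first inequality extends to $\C$ by domination.
\end{proof}

\begin{lemma}\label{barrier}
Under the hypotheses of Theorem \ref{Tpt}, there is an $\eps$-barrier at $E$ for every $\eps$. Under the standing assumptions alone, the same holds for almost every $E\in\mathcal B$, with $\rho=\mu'(E)$.
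\end{lemma}

\begin{proof}
Given $J$, choose $\chi\in C^\infty(\R)$ with $0\le\chi\le1$, $\chi=0$ on $J$ and $\chi=1$ off $2J$. Extend it to both half-planes by the Poisson integral. Then $\chi=1+L_{\kappa\,dx}$, where
\[
\kappa(x)=\frac1\pi\partial_y\chi(x+i0)=\frac1{\pi^2}\,\mathrm{p.v.}\!\int\frac{\chi(t)-\chi(x)}{(t-x)^2}\,dt .
\]
The function $\kappa$ is $O(\jb x^{-2})$, has integral zero, and is nonpositive off $2J$.

Under the hypotheses of Theorem \ref{Tpt}, take $J$ small and centered at $E$, $S=3J$, and $W=\eta\chi$. Then (W1)--(W4) hold for small $\eta>0$.

For the second statement fix $\eps$ and $E_0\in\mathcal B$. Put $\rho_0=\mu'(E_0)$ and $J=[E_0-r,E_0+r]$. Let $S$ consist of the points of $3J\cap\supp\mu$ at which
\[
\rho_0/2\le\mu'\le2\rho_0,\qquad h\ge h(E_0)/2,
\]
with a null set carrying the singular part of $\mu$ removed. Set
\[
b=\gamma\,(\mu+\rho_0\,dx)|_{3J\setminus S}.
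\]
Since $E_0\in\mathcal B$, both $|3J\setminus S|$ and $\|b\|$ are $o(r)$. For small $r$ apply Lemma \ref{sweep} with $\lambda=\rho_0/4$. Choose $\eta>0$ with $\eta\|\kappa\|_\infty\le\eps\rho_0/16$, and define
\[
W=W_0+\eta\chi,\qquad\omega=(\tau+\eta\kappa)\,dx-b .
\]
The measure $b$ is dominated by $b_1=\gamma(\mu+\rho_01_{3J}dx)$, whose potential is continuous. Thus $L_b=L_{b_1}-L_{b_1-b}$ is both upper and lower semicontinuous, and $W$ is continuous.

Property (W1) holds because $W\ge\eta\chi$. Properties (W2) and (W3) follow from these inequalities:
\[
\begin{array}{lll}
\text{on }S:&\mu+\omega\le3\rho_0\,dx,&\mu-\omega\ge\frac18\rho_0\,dx,\quad\mu\le2\rho_0\,dx;\\[2pt]
\text{on }3J\setminus S:&\mu+\omega\le0,&\mu-\omega\ge\gamma\mu+\rho_0\,dx;\\[2pt]
\text{off }3J:&\mu+\omega\le\mu,&\mu-\omega\ge0 .
\end{array}
\]

It remains to find points where (W4) holds. Let $S_1=S\cap J\cap\{\tau\le\eps\rho_0/16\}$. Since $\int\tau=o(r)$, we have $|J\setminus S_1|=o(r)$. Almost every $E\in S_1$ is a density point of $S$ and satisfies $W(E)=0$. In the upper half-plane $\nabla W$ is given by the Cauchy integral of $\omega$. So at almost every $E$ it has a finite nontangential limit $(a,\pi\omega'(E))$. At a point of $S_1$ with all these properties,
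\[
W^{(N)}(z)\to\frac{a\re z+\pi\omega'(E)\im z}{\mu'(E)}
\]
locally uniformly in $\HH$. As $W\ge0$, we must have $a=0$. Almost everywhere on $S_1$ we have $\omega'\le\eps\rho_0/8$ and $\mu'\ge\rho_0/2$, and (W4) follows.

We have shown that the set of points of $\mathcal B$ with no $\eps$-barrier has outer density zero at every point of $\mathcal B$. By the Lebesgue density theorem, which holds for outer measure, this set is null. Now let $\eps$ run through a sequence tending to zero.
\end{proof}

\subsection{Proof of (B)}
Let $W$ be an $\eps$-barrier, and let $\deg p\le N$ and $[p]_m=1$. Write $(\mu+\omega)^{(N)}=\alpha-\alpha'$ for the Jordan decomposition, so that $\|\alpha\|=\|\alpha'\|+N$. Set
\[
f=\log|\hat p|-u_N-W^{(N)}=\log|p|+L_{\alpha'}-L_\alpha+\const .
\]
By (A) and (W4) it suffices to prove
\begin{equation}\label{fbound}
f(z)\le C+C\log\jb z,\qquad z\in\C .
\end{equation}

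\emph{Step 1: away from $E$.} Cover $\supp\mu$ by finitely many compact intervals $I\subset\Sigma$ on each of which $V$ oscillates by at most $\delta/2$. For small $s>0$ choose $c>0$ with $|I\cap\{h<c\}|\le s|I|$ for each $I$. Let $q$ be a polynomial of degree at most $N$. By Chebyshev's inequality, $|q|^\beta\le(cs|I|)^{-1}\int_I|q|^\beta h$ on $I$, outside a set of measure at most $2s|I|$. Remez's inequality says that removing such a set lowers the supremum of $|q|$ by a factor at most $e^{C_1N\sqrt s}$, with $C_1$ absolute. Fixing $s$ small, we obtain
\[
\sup_I|q|^\beta e^{-\beta NV}\le Ce^{3\beta\delta N/4}\int_I|q|^\beta e^{-\beta NV}h\,dx .
\]
Rescale this inequality and use $\jb\xi\le CN$ on $I^{(N)}$. For large $N$ it gives $\log|\hat p|-u_N\le\delta N$ on $\supp\nu_N$. By (W1),
\begin{equation}\label{far}
f\le0\qquad\text{on }(\supp\mu\setminus3J)^{(N)} .
\end{equation}

\emph{Step 2: near $E$.} Let $c_0=\inf_Sh/h(E)$. On $S^{(N)}$ we have $c_0e^{\beta f}\le|\hat p|^\beta w_N$. Hence the set
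\[
T=\{\xi\in S^{(N)}:\ c_0e^{\beta f(\xi)}>\jb\xi^m\}
\]
has measure at most one. By (W2), $\alpha|_T$ has density at most $M/\rho$. For real $t$ and all $z$,
\[
\frac{\min(1,|z-t|)}{2\jb z}\le\frac{|z-t|}{\jb t}\le\jb z .
\]
It follows that
\[
g(z)=\int_T\log\frac{|z-t|}{\jb t}\,d\alpha(t)\qquad\text{satisfies}\qquad|g(z)|\le C+C\log\jb z .
\]
As $E$ is a density point of $S$, the set $(S^{(N)}\cap[-1,1])\setminus T$ has measure at least $\frac12$ for large $N$. Let $\lambda$ be normalized Lebesgue measure on it. Then $|L_\lambda(z)-\log\jb z|\le C$.

\emph{Step 3: domination.} Let $k>M/\rho$ be a large constant and $\tilde\alpha=\alpha|_{\R\setminus T}+k\lambda$. By (W2), $\tilde\alpha$ has compact support and finite energy, and it is carried by the union of $S^{(N)}\setminus T$ and the set in \eqref{far}. On this union $f\le C+(m/\beta)\log\jb\xi$. So if $k$ is large enough,
\[
f+g-kL_\lambda\le C\qquad\tilde\alpha\text{-almost everywhere}.
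\]
The left side equals $\log|p|+L_{\alpha'}-L_{\tilde\alpha}+\const$, and $\deg p+\|\alpha'\|\le\|\alpha\|<\|\tilde\alpha\|$. By domination the inequality holds on $\C$. This proves \eqref{fbound}.

\subsection{Proof of (C)}
Let $W$ be an $\eps$-barrier. By (W3), $\sigma=(\mu-\omega)^{(N)}$ is a positive nonatomic measure of mass $N$. Choose $t_1<\dots<t_{N-1}$ that divide $\R$ into $N$ intervals of $\sigma$-mass one. We call these intervals cells. Put $n=\sum_j\delta_{t_j}$ and $Q(z)=c\prod_j(z-t_j)$, where $c$ is chosen so that $\log|\hat Q|=u_N-W^{(N)}$ at $z=i$.

The distribution functions of $\sigma$ and $n$ differ by at most one. Integrating by parts, we get for $z\in\HH$
\begin{equation}\label{atom}
\big|\log|\hat Q(z)|-u_N(z)+W^{(N)}(z)\big|\le\int\Big|\frac1{t-z}-\frac1{t-i}\Big|\,dt\le C_0\log\jb z ,
\end{equation}
with $C_0$ absolute. Combining \eqref{wN}, \eqref{theta} and \eqref{atom}, we find on $\Sigma^{(N)}$
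\begin{equation}\label{Qw}
\begin{aligned}
|\hat Q(\xi)|^\beta w_N(\xi)\le C\jb\xi^{C_0\beta}\exp\Big(\beta\big[&\theta*\nu_N(\xi)-\theta*n(\xi)\\
&-W^{(N)}(\xi+i)-(V-U)^{(N)}(\xi)\big]\Big).
\end{aligned}
\end{equation}

Consider first $\xi\notin(2J)^{(N)}$. The function $U$ is uniformly continuous, so $\theta*\nu_N=o(N)$ uniformly by \eqref{theta}. By (W1), $W^{(N)}(\xi+i)\ge\delta N$. By \eqref{growth} and \eqref{EL}, $V-U\ge\max(0,c\log\jb x-C)$. So the integral of \eqref{Qw} over this region tends to zero, even after multiplication by any fixed power of $\jb\xi$.

Now let $\xi\in(2J)^{(N)}$. The part of $\nu_N$ outside $(3J)^{(N)}$ contributes $O(1/N)$ to $\theta*\nu_N(\xi)$. So (W3) gives $\theta*\nu_N\le C+\gamma^{-1}\theta*\sigma$. Let $\sigma_\xi$ be the restriction of $\sigma$ to the cell containing $\xi$. Any other cell contributes at most $\theta(\xi-t_j)$ to $\theta*\sigma(\xi)$, where $t_j$ is its endpoint nearest to $\xi$. These endpoints are distinct, so $\theta*\sigma\le\theta*n+\theta*\sigma_\xi$ at $\xi$. Since $\gamma\ge\max(2,2\beta)$, we conclude that
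\[
\beta\,(\theta*\nu_N-\theta*n)(\xi)\le C+\tfrac12\,\theta*\sigma_\xi(\xi)-\tfrac\beta2\,\theta*n(\xi).
\]
Let $I\subset(2J)^{(N)}$ be an interval of length at most one containing $k$ of the points $t_j$. It meets at most $k+1$ cells in positive measure, and $\theta*n\ge k\theta(1)$ on $I$. By \eqref{jensen},
\[
\int_Ie^{\beta(\theta*\nu_N-\theta*n)}\,d\xi\le C(k+1)e^{-\beta k\theta(1)/2}\le C .
\]
The last two terms in the exponent of \eqref{Qw} are nonpositive. Summing over $I$, we obtain $[Q]_{C_0\beta+2}\le C$.

Fix an integer $d$ with $\beta d\ge C_0\beta+2\beta+2$. By the lower bound in (W3), $Q$ has $d$ zeros in an interval $[-R,R]$ independent of $N$. Let $q_N$ be $Q$ divided by the corresponding $d$ linear factors. For $|\xi|\ge R+1$ we have $|q_N|\le C\jb\xi^{-d}|Q|$. For $|\xi|\le R+1$, \eqref{atom} and (A) give
\[
|\hat q_N(\xi)|\le|\hat q_N(\xi+i)|\le|\hat Q(\xi+i)|\le C,
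\]
and $w_N$ is bounded in $L^1$ there. Hence $[q_N]_{-2\beta}\le C$. The lower bound in (C) follows from \eqref{atom}, (A) and (W4). With Lemma \ref{barrier}, this completes the proof of Theorem \ref{Tpoly}. \qed

\subsection{Varying potentials}\label{ssvary}
In the setting of Remark \ref{Rvary}, define all rescaled objects from $V_N$ and $E_N$. Then $\nu_N\to d\xi$, and the barrier $W=\eta\chi$ serves for all large $N$. Beyond this, the proofs above use only a bound on $\supp\mu$, the moduli of continuity of $U$ and (on compact sets) of $V$, and the lower bound for $V-U$.

These are all uniform in $N$. Indeed $U_N\le V_N\le C$ on $[-1,1]$, so $U_N\le C+\log\jb z$ by domination. By \eqref{growth} and \eqref{EL}, the supports lie in a fixed compact interval $I$. Domination then gives $|U_N-U|\le\sup_I|V_N-V|\to0$. So (A)--(C) hold with $u=\pi\im z$, and $w_N\to1$ locally uniformly. The rest of the proof is unchanged.

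\section{Lagrange interpolation and proof of Theorem \ref{Tlim}}\label{s5}

\subsection{Bounds for the characteristic polynomial}
Fix $\eps$ and let $q=q_N$ be given by (C). Write $P=P_N$ and $P_j=P/(z-\xi_j)$. Given the other points, $\xi_j$ has density $|\hat P_j|^\beta w_N/[P_j]_0$. Conditioning on those points, we obtain the identity
\[
\E\bigg[\frac{|q(\xi_j)|^\beta\jb{\xi_j}^{2\beta}}{|P_j(\xi_j)|^\beta}\,[P_j]_2\bigg]=[q]_{-2\beta}\ \E\frac{[P_j]_2}{[P_j]_0}=[q]_{-2\beta}\ \E\jb{\xi_j}^{-2}.
\]
Since $|\xi-\xi_j|\le\jb\xi\jb{\xi_j}$, we have $[P_j]_2\ge\jb{\xi_j}^{-\beta}[P]_{\beta+2}$. Summing over $j$ gives
\begin{equation}\label{Y}
\E Y_N^\beta\le C\,\E\Lambda_N,\qquad Y_N=[P]_{\beta+2}^{1/\beta}\ \max_j\frac{|q(\xi_j)|\jb{\xi_j}}{|P'(\xi_j)|}.
\end{equation}

As $\deg q<N$, Lagrange's formula reads
\[
\frac{q(z)}{P(z)}=\sum_j\frac{q(\xi_j)}{P'(\xi_j)(z-\xi_j)} .
\]
For $z\in\HH$ we have $\jb{\xi_j}\le2\jb z|z-\xi_j|$. This gives the first inequality below, and (B) gives the second:
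\begin{equation}\label{two}
\frac{|\hat q(z)|}{2\jb z\,\Lambda_NY_N}\le|F_N(z)|\le C\jb z^Ce^{u(z)+\eps\im z}.
\end{equation}
Both hold on any compact subset of $\HH$ once $N$ is large.

Next, $1+3s\ge4^s$ for $0\le s\le1$. Therefore
\[
\Big|\frac{F_N(2i)}{F_N(i)}\Big|^2=\prod_j\big(1+3\jb{\xi_j}^{-2}\big)\ge4^{\Lambda_N}.
\]
By \eqref{two} and (C), $2^{\Lambda_N}\le C\Lambda_NY_N$, and hence $e^{\Lambda_N/2}\le CY_N$. Jensen's inequality and \eqref{Y} now give
\[
e^{\beta\E\Lambda_N/2}\le\E e^{\beta\Lambda_N/2}\le C\,\E\Lambda_N .
\]
This forces $\E\Lambda_N\le C$. So $\E e^{\beta\Lambda_N/2}\le C$ and $\E Y_N^\beta\le C$.

\subsection{Proof of (i) and (ii)}
The zeros of $F_N$ are real, so $|F_N(x+iy)|\le|F_N(x+i(|y|+1))|$. By \eqref{two} and Montel's theorem, the laws of $F_N$ are tight. The variables $\Lambda_NY_N$ are tight for each $\eps=1/k$, $k\ge2$. Pass to a subsequence along which all of these converge jointly. By Skorokhod's theorem we may assume that they converge almost surely.

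The limit $F$ is real entire and of order at most $3/2$. By \eqref{two} and (C), the function $\phi=\log|F|-u$ satisfies, for each $\eps$,
\[
|\phi(z)|\le\eps\im z+C_\eps\log\jb z,\qquad z\in\HH,
\]
with a finite random constant $C_\eps$. In particular $F\not\equiv0$. By Hurwitz's theorem its zeros are real, and $X_N$ converges vaguely to its zero set $X$.

The harmonic function $\phi$ is $o(|z|)$ in $\HH$, and $|\phi|\le C'\log|z+i|$ on $\partial\HH$ for a random $C'$. Apply the Phragm\'en--Lindel\"of principle to $\pm\phi-C'\log|z+i|$. This proves (i). The interior gradient estimate then gives
\begin{equation}\label{grad}
\nabla\log|F|=\nabla u+O\Big(\frac{\log\jb z}{\im z}\Big),\qquad\im z\ge2 .
\end{equation}

For (ii), note that $X\setminus I$ determines $F_I$ up to a constant factor. Indeed, by Hadamard's theorem two candidates differ by a factor $ce^{az}$ with $a$ real, and (i) forces $a=0$.

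Suppose first that the endpoints of $I$ are almost surely not in $X$. Given $X_N\setminus I$, the points of $X_N$ in $I$ have density proportional to $|\Delta(\xi)|^\beta\prod_j|F_{N,I}(\xi_j)|^\beta w_N(\xi_j)$, where $F_{N,I}$ is defined like $F_I$. Almost surely $X_N(I)=X(I)$ for large $N$, and $F_{N,I}\to F_I$ locally uniformly. By (A), the normalized densities converge in $L^1$ to the one in (ii). The law of $X_N$ is invariant under resampling the points in $I$ from the conditional density. Testing against bounded continuous functions of the configuration, we see that the law of $X$ is invariant under the limiting resampling. This is (ii) for $I$. Such intervals exhaust $\R$. So (ii) follows for all bounded intervals by further conditioning, and $X$ is simple.

\subsection{Proof of (iii) and (iv)}
If \eqref{disc} holds, Hadamard's theorem gives $\log|F|=H_X+\alpha\re z+\const$ with $\alpha$ real. Letting $z=iy\to i\infty$ in \eqref{grad} proves (iii).

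Now let $u=\pi\im z$. Then \eqref{grad} says that $F'/F=-i\pi+O(\log\jb z/\im z)$. Hadamard's theorem also gives
\[
-\im\frac{F'}F(s+2i)=\sum_{t\in X}\frac2{(s-t)^2+4}.
\]
In particular $X([s-1,s+1])=O(\log(2+|s|))$. Integrate the last display over $0\le s\le x$. On the left, deform the path so that it runs from $2i$ to $xi$, then to $x+xi$, then to $x+2i$. The result is $\pi x+O(\log^2x)$.

On the right, a point $t$ contributes $\pi1_{[0,x]}(t)$ with an error. The error is $O(\jb t^{-1}+\jb{t-x}^{-1})$ if $|t|\le2x$, and $O(x/t^2)$ otherwise. By the local bound on $X$, the total is $\pi X([0,x])+O(\log^2x)$. The negative half-line is treated in the same way, so \eqref{disc} holds. Then (iii) gives $\alpha=0$, and the density in (ii) becomes \eqref{DLR}. \qed

\section{Uniqueness of Gibbs states and proof of Theorem \ref{Tuniq}}\label{s6}

\subsection{Translation invariance}
The next lemma follows the method of Fr\"ohlich and Pfister \cite{FP}, which was applied to the one-dimensional log-gas in \cite{AS,CL}.

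\begin{lemma}\label{stat}
A Gibbs state is stationary and has intensity one.
\end{lemma}

\begin{proof}
Fix $t\in\R$. For large $n$ let
\[
\psi(x)=t\min\{1,(2-n^{-1}\log|x|)_+\},\qquad T_\pm(x)=x\pm\psi(x).
\]
The maps $T_\pm$ are bi-Lipschitz homeomorphisms. They are the identity outside $I=(-e^{2n},e^{2n})$, and they translate $[-e^n,e^n]$ by $\pm t$. Put $D(x,y)=(\psi(x)-\psi(y))/(x-y)$ and $D(x,x)=\psi'(x)$.

Let $f$ be the normalized density \eqref{DLR} for $I$. The corresponding densities for $T_\pm^{-1}X$ are $f_\pm(\xi)=f(T_\pm\xi)\prod_jT_\pm'(\xi_j)$. Evaluated at $X\cap I$,
\begin{equation}\label{hell}
\frac{\sqrt{f_+f_-}}f=\prod_{x,y\in X,\ x<y}\big(1-D(x,y)^2\big)^{\beta/2}\prod_{x\in X}\big(1-D(x,x)^2\big)^{1/2}.
\end{equation}

Let $A_n=[-e^n,e^n]$, and $A_j=\{e^{j-1}<|x|\le e^j\}$ for $j>n$. If $x\in A_j$, $y\in A_k$ and $j\le k$, then $|D(x,y)|\le Cn^{-1}(1+k-j)e^{-k}$, and $D(x,y)=0$ unless $j\le2n$. By \eqref{disc}, $X(A_j)=O(e^j)$. Hence almost surely
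\[
\sum_{x,y\in X}D(x,y)^2=O\Big(n^{-2}\sum_{j=n}^{2n}\sum_{k\ge j}(1+k-j)^2e^{j-k}\Big)=O(1/n).
\]
So \eqref{hell} tends to one. By bounded convergence its expectation, which is $\E\int\sqrt{f_+f_-}$, also tends to one. Thus the total variation distance between the laws of $T_+^{-1}X$ and $T_-^{-1}X$ tends to zero. On a fixed bounded set these configurations equal $X-t$ and $X+t$ for large $n$. This proves stationarity. The intensity is one by \eqref{disc} and the ergodic theorem.
\end{proof}

\subsection{Comparison of two Gibbs states}
As in \cite{As}, we show that the exterior configuration changes the law of $n$ consecutive points only by a factor $e^{o(n)}$. We then use the strict convexity of the interaction in the gaps, as in \cite{EHL,As}.

Let $X$ and $\tilde X$ be independent Gibbs states. Label $X$ increasingly so that $x_{-1}\le0<x_0$. For large $n$ put
\[
y_j=s_n(x_j-x_0),\qquad s_n=\frac n{x_n-x_0},\qquad\ell=n^{1/4},\qquad d(y)=\min(y,n-y).
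\]
By \eqref{disc}, almost surely
\begin{equation}\label{yj}
s_n=1+O(n^{-1}\log^2n),\qquad y_j=s_nj+O(\log^2(2+|j|)).
\end{equation}
In particular $|y_j-j|\le\ell$ for $|j|\le2n$ when $n$ is large.

Condition on all $x_j$ with $j\notin\{1,\dots,n-1\}$. Apply \eqref{DLR} on intervals exhausting $\R$. The conditional law $\Q$ of $(y_1,\dots,y_{n-1})$, on the simplex $0<y_1<\dots<y_{n-1}<n$, has density
\[
f(y)\propto|\Delta(y)|^\beta\prod_{j=1}^{n-1}e^{\beta H(y_j)},\qquad H'(y)=\mathrm{p.v.}\!\!\sum_{j\notin\{1,\dots,n-1\}}\frac1{y-y_j}.
\]
Define $\tilde y_j$, $\tilde\Q$ and $\tilde H$ from $\tilde X$ in the same way.

\emph{Step 1: the two conditional laws are comparable.} Almost surely, for large $n$,
\begin{equation}\label{Hdiff}
|H'(y)-\tilde H'(y)|\le C\ell/d(y),\qquad0<y<n,
\end{equation}
with $C$ absolute. To prove this, let $r$ be the distance from the index $j$ to $[0,n]$. Each term with $r\le2\ell$ is at most $1/d(y)$. For the other indices with $|j|\le2n$, corresponding terms differ by at most $2\ell/(d(y)+r/2)^2$. For $|j|>2n$, pair $j$ with $-j$ and use \eqref{yj}. These indices contribute $O(n^{-1}\log^2n)$ in total. Adding the three parts gives \eqref{Hdiff}.

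Let $\Gamma$ be the part of the simplex where $|y_j-j|\le\ell$ and $d(y_j)\ge1/n$ for $0<j<n$. On $\Gamma$, by \eqref{Hdiff}, the values of $H-\tilde H$ at $y_j$ and at $j$ differ by at most $C\ell^2/d(j)$ if $d(j)\ge2\ell$, and by at most $C\ell\log n$ otherwise. So $\log(d\tilde\Q/d\Q)$ oscillates by at most $C\sqrt n\log n$ on $\Gamma$. Whenever \eqref{Hdiff} holds, every Borel set $A$ therefore satisfies
\begin{equation}\label{comp}
\tilde\Q(A\cap\Gamma)\le e^{C\sqrt n\log n}\,\Q(A)/\Q(\Gamma).
\end{equation}

We claim that $\Q(\Gamma)$ and $\tilde\Q(\Gamma)$ tend to one in probability along a common sequence of $n$. In view of \eqref{yj}, only the condition on the last gap needs attention. Let $e(\eta)$ be the expected number of points of $X$ in $(0,1]$ whose left gap is less than $\eta$. Since $X$ is simple and has finite intensity, $e(\eta)\to0$ as $\eta\to0$. By stationarity,
\[
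\frac1L\sum_{n=L+1}^{2L}\Prob\{x_n-x_{n-1}<2/n\}\le3e(2/L)+\Prob\{x_{2L}>3L\}\to0 .
\]
The same holds for $\tilde X$, and the claim follows. From now on $n$ runs through this sequence.

\emph{Step 2: concentration under $\Q$.} Fix $k$ and $\varphi\in C_c^\infty((0,\infty)^k)$. With $g_j=y_j-y_{j-1}$ put
\[
\Phi(y)=\frac1n\sum_{j=0}^{n-k}\varphi(g_{j+1},\dots,g_{j+k}).
\]
The density $f$ is $\prod_{j=1}^ng_j^\beta$ times a log-concave function. Also $\log\frac{a+b}{2\sqrt{ab}}\ge\frac12\big(\frac{a-b}{a+b}\big)^2$ for $a,b>0$. So for two points $y,y'$ of the simplex,
\[
\log\frac{f((y+y')/2)}{\sqrt{f(y)f(y')}}\ge\frac\beta2\sum_{j=1}^n\Big(\frac{g_j-g_j'}{g_j+g_j'}\Big)^2\ge cn\,|\Phi(y)-\Phi(y')|^2 .
\]
The last step uses the Cauchy--Schwarz inequality and the bound
\[
|\varphi(g)-\varphi(g')|\le C\sum_{j=1}^k\frac{|g_j-g_j'|}{g_j+g_j'}.
\]
The Pr\'ekopa--Leindler inequality now gives $\Q\{\Phi\le a\}\,\Q\{\Phi\ge a+\eta\}\le e^{-2c\eta^2n}$ for all $a$ and all $\eta>0$. If $m_n$ is a median of $\Phi$ under $\Q$, then
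\begin{equation}\label{conc}
\Q\{|\Phi-m_n|\ge\eta\}\le4e^{-2c\eta^2n}.
\end{equation}
The constant $c$ depends only on $\beta$ and $\varphi$.

\emph{Step 3: conclusion.} By \eqref{comp} and \eqref{conc}, both $\Phi(y)-m_n$ and $\Phi(\tilde y)-m_n$ tend to zero in probability. As $\Phi$ is bounded, $\E\Phi(y)-\E\Phi(\tilde y)\to0$.

By \eqref{disc} and \eqref{yj}, $\Phi(y)$ differs almost surely by $o(1)$ from
\[
\frac1n\sum_{x_j\in(0,n]}\varphi(x_{j+1}-x_j,\dots,x_{j+k}-x_{j+k-1}).
\]
This average is bounded by a constant, because $\varphi$ vanishes when a gap is small. By Lemma \ref{stat}, its expectation is the expectation of $\varphi$, evaluated on $k$ consecutive gaps, under the Palm measure of $X$. The same holds for $\tilde X$.

Since $k$ and $\varphi$ are arbitrary, the stationary gap sequences of the two Palm measures have the same law. A simple stationary point process of finite intensity is determined by its Palm measure. Hence $X$ and $\tilde X$ have the same law. \qed

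\end{document}
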